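\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\bbH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\CLE}{CLE}
\DeclareMathOperator{\CR}{CR}
\let\Re\undefined
\let\Im\undefined
\DeclareMathOperator{\Re}{Re}
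\DeclareMathOperator{\Im}{Im}

\begin{document}

\title{Integrability of CLE via sewing of minimal model correlation functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the conformal loop ensemble (CLE) realizes the Virasoro minimal models. For every rational $\kappa\in(4,8)$ other than $6$, we attach heights to the loops of a nested $\CLE_\kappa$. We show that all multipoint functions of the resulting order parameters, in any simply connected domain, equal those of the diagonal minimal model with the same central charge. In particular they are conformal blocks, and they solve the BPZ equations in the bulk variables. For $\kappa=24/5$ this determines every $n$-point function of the magnetization in the continuum three-state Potts model. For each unitary minimal model we obtain conformally covariant random distributions whose moments are the correlation functions of its order parameters. The proof matches the way an SLE exploration cuts a domain into pieces with the sewing of conformal blocks.
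\end{abstract}

\section{Introduction}

Two-dimensional critical phenomena have a geometric and an algebraic description. The geometric one is given by the Schramm--Loewner evolution (SLE) and the conformal loop ensemble (CLE)~\cite{She,SW}, which describe scaling limits of interfaces. The algebraic one is conformal field theory (CFT), whose basic examples are the minimal models of Belavin, Polyakov and Zamolodchikov (BPZ)~\cite{BPZ}. Minimal models are exactly solvable: their correlation functions are built from conformal blocks, which satisfy linear differential equations and have integral representations~\cite{DF}. It is a long-standing problem to recover these functions from the random curves.

Ang, Holden and Sun~\cite{AHS} showed that exact formulas for SLE can be extracted from Liouville CFT by conformal welding. The program that grew out of their work has produced the three-point nesting function of CLE on the sphere~\cite{ACSW}. Recent related results include boundary four-point connectivities~\cite{Cai} and a derivation of two-point functions in the disk~\cite{JSW}; see also~\cite{MW} for an approach to such formulas by SLE martingales. For an arbitrary number of bulk points, exact correlation functions of CLE have to our knowledge been available only when there is an underlying free field. This is the case for $\kappa=4$ (see~\cite{Dub}) and for the Ising model (see~\cite{CHI}). In this paper we compute correlation functions with any number of bulk points for a dense set of $\kappa\in(4,8)$, and identify them with those of the minimal models; see Theorem~\ref{thm:main}.

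\subsection{An integrability result on $\CLE_\kappa$}\label{subsec:result}

Throughout the paper $p,q$ are coprime integers with $3\le p<q<2p$, and
\begin{equation}
\kappa=\frac{4q}{p},\qquad \mathsf c=1-\frac{6(q-p)^2}{pq}.
\end{equation}
Thus $\kappa$ is an arbitrary rational number in $(4,8)\setminus\{6\}$. For $a,b,m\in\{1,\dots,q-1\}$ let
\begin{equation}\label{eq:chain}
\chi_m(a)=\frac{\sin(\pi am/q)}{\sin(\pi m/q)},\qquad d_a=\chi_{q-p}(a),\qquad
P(a,b)=\frac{d_b}{d_2d_a}\1_{|a-b|=1},\qquad \varphi_m(a)=\frac{\chi_m(a)}{d_a}.
\end{equation}
The numbers $d_a$ are nonzero. Since $\chi_m(a-1)+\chi_m(a+1)=\chi_m(2)\chi_m(a)$, the rows of $P$ sum to one and $P\varphi_m=\lambda_m\varphi_m$ with $\lambda_m=\chi_m(2)/d_2$. In the \emph{unitary case} $q=p+1$ the matrix $P$ is stochastic. Otherwise it has entries of both signs.

A \emph{labeled domain} is a simply connected domain $D\subsetneq\C$ with boundary labels in $\{1,\dots,q-1\}$ of one of two kinds. In a \emph{plain} domain the whole boundary has one label. In a \emph{Dobrushin} domain two complementary boundary arcs have labels $a,b$ with $|a-b|=1$. The \emph{loop configuration} in a plain domain is a nested $\CLE_\kappa$. In a Dobrushin domain it consists of a chordal $\SLE_\kappa$ separating the two arcs, together with an independent nested $\CLE_\kappa$ in each complementary component. Each such component takes the label of the arc on its side of the curve.

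We now give each loop a \emph{height} by running $P$ along the nesting tree. If the parent of a loop has height $a$, then the loop gets height $b$ with weight $P(a,b)$. For an outermost loop, $a$ is the label of its domain. If $Y$ depends on the heights of finitely many loops, we write $\langle Y\rangle$ for the weighted sum of $Y$ over the heights of these loops and their ancestors. Including more loops in the sum does not change it. In the unitary case the heights are random variables and $\langle\cdot\rangle$ is the conditional expectation given the loops.

We write $\CR(z,U)$ for the conformal radius of $U$ seen from $z$. The conformal radius of a loop surrounding $z$ is that of its complementary component containing $z$. Let $H_\eps(z)$ be the height of the innermost loop that surrounds $z$ and has conformal radius larger than $\eps$. If there is no such loop, $H_\eps(z)$ is the label of the domain containing $z$. For $m\in\cM:=\{1,\dots,p-1\}\setminus\{q-p\}$ we define the \emph{order parameter}
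\begin{equation}\label{eq:field}
\Phi^\eps_m(z)=\frac{\varphi_m(H_\eps(z))}{k_m\,\eps^{x_m}},\qquad
x_m=\frac{m^2-(q-p)^2}{2pq},\qquad
k_m=\frac{m\big(\cos\frac{\pi(q-p)}q-\cos\frac{\pi m}q\big)}{\pi p\,x_m\sin\frac{\pi m}q}.
\end{equation}
Note that $k_m>0$ and $x_m<1-\kappa/8$.

The diagonal minimal model of central charge $\mathsf c$ has a primary field of weights $(x_m/2,x_m/2)$ for each $m\in\cM$. It also has a Cardy boundary condition~\cite{Car89} with Kac indices $(a,1)$ for each label $a$. Given $m_1,\dots,m_n\in\cM$, let $F_D(z_1,\dots,z_n)$ be the correlation function of the corresponding fields in the labeled domain $D$. We normalize each field so that its one-point function for the label $1$ is $\CR(z,D)^{-x_m}$. The precise definition is Definition~\ref{def:F}. For instance, if $D$ is the upper half plane $\bbH$ with label $1$, then $F_D$ is the conformal block with insertions at $z_1,\bar z_1,\dots,z_n,\bar z_n$ in which every pair $z_i,\bar z_i$ fuses into the identity.

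\begin{theorem}\label{thm:main}
Let $D$ be a labeled domain, let $z_1,\dots,z_n\in D$ be distinct, and let $m_1,\dots,m_n\in\cM$. Then
\[
\lim_{\eps_1,\dots,\eps_n\to0}\ \E\Big\langle\prod_{i=1}^n\Phi_{m_i}^{\eps_i}(z_i)\Big\rangle=F_D(z_1,\dots,z_n).
\]
In particular the limit is real analytic and conformally covariant, and for $D=\bbH$ with one label it satisfies the BPZ equations of the minimal model at each $z_i$ and $\bar z_i$.
\end{theorem}

As an example, take $D=\bbH$ with label $1$ and $m_1=m_2=2p-q$. The BPZ equation is then of second order, and the limit is
\[
(4\Im z_1\Im z_2)^{1-\frac6\kappa}(1-\xi)^{\frac2\kappa}\,{}_2F_1\Big(\frac4\kappa,1-\frac4\kappa;2-\frac8\kappa;\xi\Big),\qquad \xi=\frac{4\Im z_1\Im z_2}{|z_1-\bar z_2|^2}.
\]
For $\kappa=16/3$ this agrees with the Ising spin correlation of~\cite{CHI}.

The continuum three-state Potts model is obtained by coloring the clusters of a nested $\CLE_{24/5}$ in $D$. We regard $\partial D$ as a loop of generation $0$ with color $1$, and give all other loops of even generation independent uniform colors in $\{1,2,3\}$. Consider the innermost loop around $z$ with conformal radius larger than $\eps$. Let $\sigma_\eps(z)$ be $1$ if this loop has color $1$, $-\frac12$ if it has another color, and $0$ if its generation is odd.

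\begin{corollary}\label{cor:potts}
Let $(p,q)=(5,6)$ and give $D$ the label $1$. For all $n$ and all distinct $z_1,\dots,z_n\in D$,
\[
\lim_{\eps\to0}\eps^{-2n/15}\,\E[\sigma_\eps(z_1)\cdots\sigma_\eps(z_n)]=k_3^n\,F_D(z_1,\dots,z_n),\qquad m_1=\dots=m_n=3.
\]
Thus the limit is a conformal block of central charge $4/5$ with $2n$ insertions of weight $1/15$. It satisfies a BPZ equation of order six at each insertion.
\end{corollary}

Our results concern the continuum. Convergence of critical FK loops to CLE for cluster weights in $[1,4]$ is the subject of the preprint~\cite{OAI}. We do not use it, and we do not treat lattice spins. We also do not treat $\kappa\le4$, irrational $\kappa$, or $\kappa=6$, where the minimal model is trivial.

\subsection{Two perspectives on the unitary minimal models}\label{subsec:fields}

In representation theory a minimal model is a consistent system of correlation functions, built from modules of the Virasoro algebra~\cite{BPZ,Hua96,FFFS}. This construction involves no probability measure. In statistical mechanics the same functions should be moments of a random field. Huse~\cite{Huse} identified the unitary minimal models with the critical height models of Andrews, Baxter and Forrester~\cite{ABF}. Pasquier~\cite{Pas1,Pas2} rewrote these as loop models and described their order parameters through eigenvectors of the Dynkin diagram. The definition~\eqref{eq:chain} is his, transplanted to CLE; see~\cite{Car07,HGJS} for further discussion in the physics literature. For the Ising model the random field was constructed by Camia, Garban and Newman~\cite{CGN}. Our second theorem constructs it for every unitary minimal model.

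\begin{theorem}\label{thm:field}
Suppose $q=p+1$, and let $D$ be a labeled domain.
\begin{enumerate}[(i)]
\item For each $m\in\cM$, the field $\Phi^\eps_m$ converges in probability in $H^{-2}_{\rm loc}(D)$ to a random distribution $\Phi_m$. For all $f_1,\dots,f_n\in C_c^\infty(D)$,
\[
\E\Big[\prod_{i=1}^n(\Phi_{m_i},f_i)\Big]=\int_{D^n}F_D(z_1,\dots,z_n)\prod_{i=1}^nf_i(z_i)\,d^2z_i .
\]
\item Let $f$ be a conformal map on $D$, and let $\widetilde\Phi_m$ be the field built from the images of the loops with the same heights. Then $\Phi_m=|f'|^{x_m}\,\widetilde\Phi_m\circ f$ almost surely.
\item For any single boundary label, $F_{L\D}(z_1,\dots,z_n)$ converges as $L\to\infty$ to the correlation function of the diagonal minimal model on the sphere.
\end{enumerate}
\end{theorem}

Here $\Phi_m$ is the primary field with Kac indices $(m,m)$. The field $\Phi_2$ is the Ising spin when $p=3$ and the tricritical Ising spin when $p=4$.

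\subsection{Integrability of CLE through exploration and sewing}\label{subsec:outline}

In~\cite{AHS} an SLE curve cuts a random surface into independent pieces, and one compares Liouville correlation functions before and after the cut. We make a comparison of the same kind in the minimal model, without a random surface. The principle that CFT correlation functions give SLE local martingales is due to Bauer and Bernard~\cite{BB}; see also~\cite{KM}. To turn it into a formula for CLE, one has to follow these local martingales through the birth of loops and the disconnection of marked points, and prove uniform integrability. The proof has four steps.
\begin{enumerate}
\item Show that $F_D$ factorizes when the domain is pinched, with a uniform bound.
\item Show that averaging over the height of a newborn loop with the weights $P(a,b)$ removes the singularity of $F_D$ at its birth.
\item Explore the CLE until every marked point is alone in a plain domain, and bound the joint negative moments of the final conformal radii.
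\item Apply optional stopping, and finish with the one-point law of Schramm, Sheffield and Wilson~\cite{SSW}.
\end{enumerate}

The first two steps rest on the sewing of conformal blocks, and on the description of boundary correlation functions by ribbon graphs due to Felder, Fr\"ohlich, Fuchs and Schweigert~\cite{FFFS}. A thin neck between two boundary arcs only transmits the modules with Kac indices $(j,1)$, and the lowest of these gives a product. The second step is the graphical identity that decomposes a tensor product into simple modules.

The difficulty in the third step is that $x_m$ can be close to $1-\kappa/8$. The conformal radius of the first loop around a point has negative moments only up to the smaller order $1-\frac2\kappa-\frac{3\kappa}{32}$~\cite{SSW}. So we cannot wait until loops surround the points separately. We stop as soon as the exploration disconnects them, and control all the points together by a single supermartingale.

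\medskip
\noindent{\bf Organization of the paper.} Section~\ref{sec:cft} defines $F_D$ and carries out the first two steps. Section~\ref{sec:explore} carries out the third. The theorems are proved in Section~\ref{sec:proof}. Two elementary computations are placed in the appendices.

\section{Conformal blocks and boundary correlation functions}\label{sec:cft}

\subsection{Preliminaries on minimal models}

We recall the facts from CFT that we use. Let $\cC$ be the category of modules of the simple Virasoro vertex operator algebra of central charge $\mathsf c$. It is semisimple, with self-dual simple objects $L_{r,s}\cong L_{q-r,p-s}$ of lowest weights
\[
h_{r,s}=\frac{(pr-qs)^2-(q-p)^2}{4pq},\qquad 1\le r<q,\quad 1\le s<p;
\]
see~\cite{Wang}. By theorems of Huang~\cite{Hua96,Hua08}, $\cC$ is a modular tensor category whose $S$-matrix is proportional to the modular $S$-matrix of the characters.

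Let $B_a=L_{a,1}$. Then $B_1$ is the unit object, and $B_2$ has weight $\frac{6-\kappa}{2\kappa}$. The fusion rules~\cite{Wang} give
\begin{equation}\label{eq:fusion}
B_a\otimes B_{a'}\cong B_{|a-a'|+1}\oplus B_{|a-a'|+3}\oplus\dots\oplus B_{\min(a+a',\,2q-a-a')-1}.
\end{equation}
Since $q<2p$, we have
\begin{equation}\label{eq:order}
h_{j,1}<h_{j+2,1}\qquad\text{for }1\le j<q-2.
\end{equation}
For $m\in\cM$ there is a unique pair $(r,s)$ in the above range with $pr-qs=m$. Let $M_m=L_{r,s}$, which has weight $x_m/2$. The $S$-matrix is proportional to $(-1)^{rs'+r's}\sin(\pi prr'/q)\sin(\pi qss'/p)$; see~\cite[Chapter 10]{DMS}. It follows that $B_a$ has dimension $d_a$, and that a loop colored by $B_a$ around a strand colored by $M_m$ acts as the scalar $\chi_m(a)$.

We view $\widehat\C$ as the boundary of a three-dimensional ball. By a \emph{graph} we mean a $\cC$-colored ribbon graph in this ball whose ends lie at distinct points $w_1,\dots,w_N\in\widehat\C$. The end at $w_j$ is colored by a simple object of weight $h_j$, and carries a nonzero tangent vector $v_j$ pointing along the edge of the ribbon. The Reshetikhin--Turaev calculus~\cite[Chapter 2]{BK} turns a graph into a morphism from the tensor product of the colors of its ends to the unit. Such a morphism is a sum of products of intertwining operators. Its matrix element on fixed lowest weight vectors is a \emph{conformal block}, which we denote by $Z(G)$. The next two propositions state the genus zero theory of these blocks. We refer to~\cite{Hua96,Hua98,NT} for the construction and the factorization property, to~\cite{Gui} for the convergence of sewing, and to~\cite[Chapters 5 and 6]{BK} for the translation into graphs.

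\begin{proposition}\label{prop:blocks}
The numbers $Z(G)$ have the following properties.
\begin{enumerate}[(i)]
\item $Z(G)$ is a linear function of the morphism represented by $G$, and ribbons colored by the unit can be erased. If $G$ has no ends, then $Z(G)$ is its Reshetikhin--Turaev invariant. If $G$ is a single unknotted arc of weight $h$, then $Z(G)$ is a nonzero constant times $(v_1v_2)^h(w_1-w_2)^{-2h}$.
\item When the ends move and drag the graph along, $Z(G)$ is holomorphic in $(w_j,v_j)$, homogeneous of degree $h_j$ in $v_j$, and invariant under M\"obius maps.
\item $Z(G)$ satisfies the BPZ equation attached to each singular vector of the Verma module of weight $h_j$. In particular, if the end at $w_1$ has color $B_2$, then
\begin{equation}\label{eq:bpz}
\bigg[\frac\kappa2\partial_{w_1}^2+\sum_{j\ge2}\Big(\frac2{w_j-w_1}\partial_{w_j}-\frac{2h_j}{(w_j-w_1)^2}\Big)\bigg]Z(G)=0.
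\end{equation}
\end{enumerate}
\end{proposition}

Two graphs can be \emph{sewn} at two ends of the same color. We choose M\"obius coordinates $\zeta,\zeta'$ which vanish at these ends and are normalized by the tangent vectors. We then glue the spheres by $\zeta\zeta'=-t$ with $t>0$ small, and join the two ribbons.

\begin{proposition}\label{prop:sew}
Let $G$ be obtained by sewing graphs $G_1,\dots,G_l$ along the edges $e$ of a tree, with parameters $t_e$ and simple colors of weights $h_e$. Then
\[
Z(G)=\Psi\prod_et_e^{h_e},
\]
where $\Psi$ is analytic near $t=0$, jointly in $t=(t_e)$ and in the positions of the ends. Moreover $\Psi|_{t=0}=\gamma\prod_jZ(G_j)$, where $\gamma\neq0$ depends only on the colors of the sewn ends.
\end{proposition}

\subsection{Correlation functions in a labeled domain}

Let $D=\bbH$ with some labeling, and fix $z_i$ and $m_i$ as in Theorem~\ref{thm:main}. Give the ball its hyperbolic metric, and let $\Pi$ be the geodesic disk spanned by $\R\cup\{\infty\}$. Following~\cite{FFFS}, we build a graph $G$ from two parts.
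\begin{itemize}
\item For each $i$, a \emph{bulk ribbon} of color $M_{m_i}$ runs along the geodesic from $\bar z_i$ to $z_i$. It is symmetric under reflection in $\Pi$, and both of its tangent vectors equal $1$.
\item A circular \emph{boundary ribbon} lies flat in $\Pi$, close to $\partial\Pi$, and encircles all the bulk ribbons. It has color $B_a$ along an arc with label $a$. At each point where the label changes, a short leg of color $B_2$ in $\Pi$ joins it to that point of $\partial\Pi$.
\end{itemize}
In the Dobrushin case, the two trivalent vertices carry morphisms $B_a\otimes B_2\to B_b\to B_a\otimes B_2$ whose composition is the projection onto the summand $B_b$. Any other nonzero choice differs by scalars, by~\eqref{eq:fusion}.

Let $G^0$ be $G$ without the bulk ribbons. In the plain case $Z(G^0)=d_a$. In the Dobrushin case, the partial trace over $B_a$ of the projection above is $(d_b/d_2)\,\mathrm{id}_{B_2}$. Hence
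\begin{equation}\label{eq:G0}
Z(G^0)=\frac{d_b}{d_2}\,Z(\cap),
\end{equation}
where $\cap$ is a single arc of color $B_2$ in $\Pi$. In both cases $Z(G^0)\ne0$. For one bulk ribbon of color $M_m$ alone, $Z=\gamma_m(2\Im z)^{-x_m}$ with a constant $\gamma_m\neq0$.

\begin{definition}\label{def:F}
We set $F_\bbH(z_1,\dots,z_n)=Z(G)\big/\big(Z(G^0)\prod_i\gamma_{m_i}\big)$. For a labeled domain $D$ and a conformal map $f:D\to\bbH$, we transport the labels by $f$ and set
\[
F_D(z_1,\dots,z_n)=F_\bbH(f(z_1),\dots,f(z_n))\prod_{i=1}^n|f'(z_i)|^{x_{m_i}}.
\]
\end{definition}

The graph $G$ is determined up to isotopy by the points and labels, so $F_\bbH$ is single valued. By Proposition~\ref{prop:blocks}(ii) it is real analytic, and $F_D$ does not depend on $f$. From now on the marked points $z_i$ and their indices $m_i$ are fixed, and we write $x_i$ for $x_{m_i}$. For any labeled domain $U$, we write $F_U$ for the correlation function in $U$ of those marked points that lie in $U$. If $U$ is plain with label $a$ and contains only $z_i$, then the boundary ribbon acts as $\chi_{m_i}(a)$, so
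\begin{equation}\label{eq:onept}
F_U=\varphi_{m_i}(a)\CR(z_i,U)^{-x_i}.
\end{equation}

\subsection{Factorization at a thin neck}

We say that labeled domains $D_k$ converge to a labeled domain $U$ \emph{seen from $z$} if two conditions hold. The Riemann maps $\D\to D_k$ normalized at $z$ converge locally uniformly to that of $U$. In addition, the harmonic measure of the part of the boundary with any given label converges pointwise in $U$.

\begin{proposition}\label{prop:factor}
\begin{enumerate}[(i)]
\item For each $\Delta>0$ there is $C=C(\kappa,n,\Delta)$ such that
\[
|F_D|\le C\prod_i\CR(z_i,D)^{-x_i}
\]
whenever the hyperbolic distances in $D$ between the marked points are at least $\Delta$.
\item Suppose that labeled domains $D_k$ converge to $U_i$ seen from $z_i$ for each $i$, and that any two of the $U_i$ are equal or disjoint. Then $F_{D_k}\to\prod_UF_U$, where the product runs over the distinct $U_i$.
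\end{enumerate}
\end{proposition}

\begin{proof}
Put $\widehat F_D=F_D\prod_i\CR(z_i,D)^{x_i}$. This is a function of the conformal class of the marked labeled disk. It is computed as in Definition~\ref{def:F}, with tangent vectors of length $\CR(z_i,D)$ at the bulk ends. The case of one point in a plain domain is~\eqref{eq:onept}, so we assume that $G$ has at least three ends.

Take a sequence of marked labeled disks with hyperbolic distances at least $\Delta$. Along a subsequence, their doubles converge to a stable nodal sphere, by Deligne--Mumford compactness. The lower bound on the distances prevents interior points from colliding, so every node lies on the real locus. The limit is therefore the double of a tree of disks $D^1,\dots,D^l$ joined at boundary nodes. Each $D^j$ inherits labels, and is plain or Dobrushin. We claim that along the subsequence
\begin{equation}\label{eq:limit}
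\widehat F\longrightarrow\prod_{j=1}^l\widehat F_{D^j},
\end{equation}
where a disk without marked points contributes $1$.

Far along the subsequence, the disks are obtained by sewing small perturbations of the $D^j$, with parameters $t_e\to0^+$. No bulk ribbon passes through a neck. Exactly two strands of the boundary ribbon do, and their colors $B_a,B_{a'}$ satisfy $|a-a'|\le1$. In each neck we decompose the identity of these two strands according to~\eqref{eq:fusion}. This writes $G$ as a finite sum of graphs to which Proposition~\ref{prop:sew} applies. By~\eqref{eq:order}, each neck has a unique color of smallest weight $h_e$. It is $B_1$ if $a=a'$, and $B_2$ otherwise.

Consider the term in which every neck has this color. After we erase the unit ribbons, its $j$th piece is a nonzero multiple of the graph $G_j$ associated with $D^j$, because the vertex spaces are one dimensional. The multiple depends only on the labels. Therefore
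\[
Z(G)=\Big(\gamma'\prod_jZ(G_j)+o(1)\Big)\prod_et_e^{h_e},
\]
where $\gamma'\ne0$ does not depend on the colors of the bulk ribbons. Coloring the bulk ribbons by the unit gives the same formula for $G^0$ and the $G_j^0$, with the same $\gamma'$. Dividing the two formulas proves~\eqref{eq:limit}.

Thus $\widehat F$ has a finite limit along a subsequence of any sequence, which proves (i). In (ii), the hyperbolic distance between $z_i$ and $z_j$ tends to a positive limit if $U_i=U_j$, and to infinity otherwise. In any subsequential nodal limit, the disk containing $z_i$ is the limit of the disks $D_k$ uniformized at $z_i$. It is therefore isomorphic to $U_i$, with its marked points and labels. Since the conformal radii converge, \eqref{eq:limit} gives (ii).
\end{proof}

\subsection{Averaging over the height of a new loop}

Let $F_a(\mathbf z)$ denote $F_\bbH$ with the label $a$. For $V<W$, let $F_{ab}(V,W;\mathbf z)$ denote $F_\bbH$ with the label $b$ on $(V,W)$ and the label $a$ elsewhere. We have $Z(G^0)\propto(W-V)^{1-6/\kappa}$, so~\eqref{eq:bpz} at $W$ becomes
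\begin{equation}\label{eq:pde}
\bigg[\frac\kappa2\partial_W^2+\frac{\kappa-6}{W-V}\partial_W+\frac2{V-W}\partial_V
+\sum_i\Big(\frac{2\partial_{z_i}}{z_i-W}+\frac{2\partial_{\bar z_i}}{\bar z_i-W}-\Re\frac{2x_i}{(z_i-W)^2}\Big)\bigg]F_{ab}=0.
\end{equation}
By M\"obius covariance this also holds for $V=-\infty$, with the two terms involving $V$ removed. As $W-V\to0$, each $F_{ab}$ may contain a term of order $(W-V)^{8/\kappa-1}$. The weights $P(a,b)$ cancel it.

\begin{proposition}\label{prop:average}
The function $\overline F_a(V,W;\mathbf z)=\sum_bP(a,b)F_{ab}(V,W;\mathbf z)$ extends smoothly across $V=W$, and $\overline F_a(W,W;\mathbf z)=F_a(\mathbf z)$.
\end{proposition}

\begin{proof}
Let $G_a$ and $G_{ab}$ be the graphs for $F_a$ and $F_{ab}$. The projections onto the summands of $B_a\otimes B_2$ add up to the identity. Hence $\sum_bG_{ab}$ represents the same morphism as $G_a\sqcup\cap$, where the arc $\cap$ joins $V$ to $W$ outside the boundary ribbon. By~\eqref{eq:G0} and the definition of $P$,
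\[
\overline F_a\prod_i\gamma_{m_i}=\sum_b\frac{d_b}{d_2d_a}\cdot\frac{d_2\,Z(G_{ab})}{d_b\,Z(\cap)}=\frac{Z(G_a\sqcup\cap)}{Z(G_a^0\sqcup\cap)}.
\]
For small $t=W-V$, the graph $G_a\sqcup\cap$ is obtained by sewing $\cap$ to $G_a$ at the point $(V+W)/2$, along the unit color and with parameter $t$. The same holds for $G_a^0\sqcup\cap$. By Proposition~\ref{prop:sew} the ratio is analytic across $t=0$, where it equals $Z(G_a)/Z(G_a^0)$.
\end{proof}

\section{Exploration of CLE and moments of conformal radii}\label{sec:explore}

\subsection{Preliminaries on the exploration of CLE}\label{subsec:step}

We define one \emph{step} of exploration in a labeled domain $U$ that contains at least one marked point. We identify $U$ with $\bbH$ by a conformal map and run a curve $\eta$ from $0$ to $\infty$. Its Loewner maps $g_t$ solve $\partial_tg_t=2/(g_t-W_t)$.
\begin{itemize}
\item If $U$ is plain with label $a$, the conformal map is arbitrary, and $\eta$ is an $\SLE_\kappa(\kappa-6)$ with force point $0^-$. That is, $V_0=W_0=0$, $V\le W$, and
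\begin{equation}\label{eq:sde}
dW_t=\sqrt\kappa\,dB_t+\frac{\kappa-6}{W_t-V_t}\,dt,\qquad dV_t=\frac{2}{V_t-W_t}\,dt.
\end{equation}
Here $(W-V)/\sqrt\kappa$ is a Bessel process of dimension $3-8/\kappa>1$. So~\eqref{eq:sde} holds in integrated form, with absolutely convergent integrals.
\item If $U$ is Dobrushin, we send the two arcs to the two half lines, and call the label on the left $b$ and the label on the right $a$. Then $\eta$ is an $\SLE_\kappa$, and we set $V_t=-\infty$.
\end{itemize}
Let $U_t$ be the unbounded component of $\bbH\setminus\eta([0,t])$. We give its boundary arc $g_t^{-1}((V_t,W_t))$ the label $b$, and the rest of its boundary the label $a$. In the plain case $b$ stands for the height of the loop being traced. Let $T$ be the first time at which a marked point leaves $U_t$. The \emph{cells} produced by the step are the components of $\bbH\setminus\eta([0,T])$ that contain marked points, with the labels they inherit as $t\uparrow T$.

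The next proposition restates Sheffield's construction of CLE from the exploration tree~\cite{She}. It uses the continuity and reversibility of SLE proved in~\cite{RS,MS1,MS3}; see also~\cite[Section 2]{GMQ}.

\begin{proposition}\label{prop:markov}
The curve $\eta$ is continuous, tends to $\infty$, and almost surely avoids any given point of $\overline\bbH\setminus\{0\}$. The time $T$ is almost surely finite. Moreover $\eta$ can be coupled with the loop configuration in $U$ so that the following hold.
\begin{enumerate}[(i)]
\item If $U$ is plain, then during each excursion of $W-V$ the curve traces part of an outermost loop, with the interior of the loop on its left. A loop whose excursion ends before $T$ surrounds no marked point.
\item If $U$ is Dobrushin, then $\eta$ is the chordal curve of the configuration, and every cell that is disconnected from $\infty$ is plain.
\item Every cell is plain or Dobrushin. Given $\eta([0,T])$, the cells carry independent loop configurations as in Section~\ref{subsec:result}. The chordal curve in a Dobrushin cell continues the loop or curve that was being traced.
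\end{enumerate}
\end{proposition}

As $t\uparrow T$, the labeled domains $U_t$ converge, seen from $z_i$, to the cell containing $z_i$. Indeed, the Riemann maps converge by the Carath\'eodory kernel theorem. A Brownian motion started in the cell almost surely leaves it at a point other than $\eta(T)$. By continuity of $\eta$, it leaves $U_t$ at the same point and from the same side for all $t$ close to $T$. This gives the convergence of harmonic measures.

\subsection{Moments of conformal radii in one step}

Let $\delta_i=\min_{j\ne i}|z_i-z_j|$, with $\delta_1=\infty$ if $n=1$. For a simply connected domain $U\subset D$ containing $z_i$, put
\[
\rho_i(U)=\min\big(\CR(z_i,U),\delta_i\big).
\]
Distances and conformal radii are always measured in the coordinates of $D$. We call $z_i$ \emph{active} in $U$ if $\CR(z_i,U)\le\delta_i$. By Koebe's growth theorem there is a universal $\Delta_*>0$ such that an active point has hyperbolic distance at least $\Delta_*$ from every other marked point in $U$.

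The following estimate is related to the multipoint bounds of Rezaei and Zhan~\cite{RZ} for chordal SLE. We give a direct proof that also covers the force point.

\begin{lemma}\label{lem:moment}
Let $0<\alpha<1-\kappa/8$. Perform one step in a labeled domain $U\subset D$, let $U^i$ be the cell containing $z_i$, and put
\[
R=\prod_{z_i\in U}\Big(\frac{\rho_i(U)}{\rho_i(U^i)}\Big)^{\alpha}.
\]
Let $\cA$ be the event that some marked point is active in $U_t$ for some $t<T$. Then $R=1$ outside $\cA$, and $\E[R\1_\cA]\le C\,\P[\cA]$ with $C=C(\kappa,n,\alpha)$.
\end{lemma}

\begin{proof}
The first claim is clear. For one marked point $z$ and $t<T$, let
\[
\tau=-\log\CR(z,U_t),\qquad v=\arg(g_t(z)-V_t),\qquad \vartheta=\arg(g_t(z)-W_t)-v .
\]
Thus $v,\vartheta\ge0$ and $v+\vartheta<\pi$. In the plain case $v>0$. In the Dobrushin case $v\equiv0$ and $\vartheta>0$. By Appendix~\ref{app:loewner},
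\begin{equation}\label{eq:angles}
d\vartheta=\Big(\frac\kappa4-1\Big)\cot\vartheta\;\dot\tau\,dt+\frac{\sqrt{\kappa\dot\tau}}2\,dB_t,\qquad
dv=-\frac{\sin v}{2\sin\vartheta\,\sin(v+\vartheta)}\,\dot\tau\,dt .
\end{equation}

\emph{A supermartingale for one point.} Fix $\beta\in(8\alpha/\kappa,\,8/\kappa-1)$, so that $0<\beta<1$. For small $\nu,\delta>0$ and large $A$, to be chosen in this order, let
\[
r=(\sin^2\vartheta+\nu^2v^2)^{1/2},\qquad \psi=(\delta+r^\beta)\exp(Av^\beta).
\]
The function $\psi$ is bounded above and below by positive constants. With $\cL=\frac\kappa8\partial_\vartheta^2+(\frac\kappa4-1)\cot\vartheta\,\partial_\vartheta$, direct differentiation gives
\begin{align*}
\frac{(\cL+\alpha)r^\beta}{r^{\beta-2}}
&=-\beta\Big(1-\frac{\kappa(1+\beta)}8\Big)\cos^2\vartheta-\Big(\frac{\kappa\beta}8-\alpha\Big)\sin^2\vartheta
+\Big(\frac{\kappa\beta(2-\beta)}8\cos^2\vartheta+\alpha r^2\Big)\frac{\nu^2v^2}{r^2}\\
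&\le-c_0+C_0\frac{\nu^2v^2}{r^2},
\end{align*}
where $c_0,C_0>0$ do not depend on $\nu\le1$. Choose $\nu\le\min(\frac14,\frac{c_0}{2C_0})$. Note that $\psi$ increases in $v$, while $v$ decreases in time. We claim that for some $c>0$,
\begin{equation}\label{eq:drift}
\text{the drift of }e^{\alpha\tau}\psi\text{ is at most }-c\,r^{\beta-2}\,\dot\tau\cdot e^{\alpha\tau}\psi .
\end{equation}

If $v\le\nu^{-1/2}\sin\vartheta$, then $\nu^2v^2/r^2\le\nu$. So $(\cL+\alpha)(\delta+r^\beta)\le-\frac{c_0}2r^{\beta-2}+\alpha\delta$, and~\eqref{eq:drift} holds for small $\delta$.

Suppose instead that $v>\nu^{-1/2}\sin\vartheta\ge2\sin\vartheta$. Then $\sin(v+\vartheta)\le2\sin v$: for $v\le\pi/2$ we have $\sin\vartheta\le\sin v$, and for $v>\pi/2$ we have $\sin(v+\vartheta)\le\sin v$. By~\eqref{eq:angles}, $\frac d{dt}v^\beta\le-\frac\beta4v^{\beta-2}\dot\tau$. On the other hand $(\cL+\alpha)\psi/\psi\le Cr^{\beta-2}\le C\nu^{\beta-2}v^{\beta-2}$, where $C$ does not depend on $A$. So~\eqref{eq:drift} holds for large $A$.

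\emph{Several points.} We use a subscript $i$ for the quantities attached to $z_i$. Since $|\partial_\vartheta\log\psi|\le Cr^{\beta-1}$, the covariation of $\log\psi_i$ and $\log\psi_j$ grows at a rate of at most
\[
C(r_ir_j)^{\beta-1}\sqrt{\dot\tau_i\dot\tau_j}\ \le\ C(r_ir_j)^{\beta/2}\big(r_i^{\beta-2}\dot\tau_i+r_j^{\beta-2}\dot\tau_j\big).
\]
If $r_ir_j$ is below a small constant, the right side is at most $\frac cn(r_i^{\beta-2}\dot\tau_i+r_j^{\beta-2}\dot\tau_j)$, and is absorbed by~\eqref{eq:drift}. Otherwise the left side is at most $A'\sqrt{\dot\tau_i\dot\tau_j}$ for a constant $A'$. This equals $-A'\frac d{dt}\mathsf G_{ij}$, where $\mathsf G_{ij}\geq0$ is the Green function of $U_t$ at $(z_i,z_j)$; see Appendix~\ref{app:loewner}.

Let $I_t$ be the set of points that are active at time $t$, and put
\[
N_t=\exp\Big(A'\sum_{i<j\in I_t}\mathsf G_{ij}\Big)\prod_{i\in I_t}\Big(\frac{\rho_i(U)}{\rho_i(U_t)}\Big)^\alpha\psi_i .
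\]
By It\^o's formula, $N$ is a positive local supermartingale as long as $I_t$ is constant. The set $I_t$ increases, so it changes at most $n$ times. Each change multiplies $N$ by a bounded factor, because $\mathsf G_{ij}$ is bounded for active points. Moreover $N$ is bounded at the first time when $I_t\neq\emptyset$, and $\liminf_{t\uparrow T}N_t\ge C^{-1}R$. Optional stopping from that first time and Fatou's lemma finish the proof.
\end{proof}

\subsection{Separating the marked points}\label{subsec:separate}

We now iterate the steps, starting from the single cell $D$. A cell is \emph{final} if it is plain and contains exactly one marked point. As long as some cell is not final, we perform a step in the one containing the marked point of smallest index.

It remains to choose the conformal map for a step in a plain cell. Fix a large $\Delta_0>\Delta_*$, and let $\Delta$ be the hyperbolic diameter of the set of marked points in the cell. If $\Delta<\Delta_0$, we send the marked point of smallest index to $\mathrm i$. If $\Delta\ge\Delta_0$, we send two marked points at distance $\Delta$ to $e^{\mathrm i\omega}$ and $e^{\mathrm i(\pi-\omega)}$, with $\omega\in(0,\pi/2)$. None of these choices depends on the heights. Let $\cN$ be the total number of steps, and let $D_i$ be the final cell containing $z_i$.

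\begin{proposition}\label{prop:separate}
Let $0<\alpha<1-\kappa/8$ and $K>1$. If $\Delta_0$ is large enough, depending only on $\kappa,n,\alpha,K$, then $\E[K^\cN]<\infty$ and
\[
\E\bigg[\prod_{i=1}^n\Big(\frac{\rho_i(D)}{\rho_i(D_i)}\Big)^\alpha\bigg]\le C,
\]
where $C$ depends only on $\kappa,n,\alpha,\Delta_0$.
\end{proposition}

\begin{proof}
The product in the statement is the product of the variables $R$ of Lemma~\ref{lem:moment} over all steps. Say that a step \emph{splits} if it produces at least two cells. At most $2n-1$ different sets of marked points occur as the contents of a cell. It therefore suffices to treat the steps made with one such set, with bounds that are uniform in the past of the exploration.

For a single point there is at most one step, and Lemma~\ref{lem:moment} applies. Suppose that there are at least two points. After at most one step, either they have been split or their cell is plain. We group the subsequent steps into \emph{rounds}. A round is a step in a plain cell, followed by a second step if the first one leaves all the points in one Dobrushin cell. By Proposition~\ref{prop:markov}, a round either splits or ends in a plain cell. Applying Lemma~\ref{lem:moment} twice shows that its conclusion also holds for a round. The diameter $\Delta$ at the start of a round is nondecreasing, since the cells decrease.

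\emph{Rounds with $\Delta<\Delta_0$.} Let $z$ be the point of smallest index, and let $\ell$ be the largest Euclidean distance from $z$ to the other points of the set. By Koebe's theorem, $\CR(z,\cdot)\ge c\ell$ while $\Delta<\Delta_0$, and $\CR(z,\cdot)\le C\ell$ once $\Delta\ge\Delta_*$. A round that does not split runs at least until $z$ is disconnected from $\infty$. So it lowers $\log\CR(z,\cdot)$ by at least a fresh copy of one fixed, strictly positive random variable. This has two consequences. The number of rounds with $\Delta<\Delta_0$ has all exponential moments, with bounds depending only on $\Delta_0$, $\kappa$ and the original configuration. The number of rounds with $\Delta_*\le\Delta<\Delta_0$ has mean at most $C$.

Let $R'$ be the product of $R$ over all rounds with $\Delta<\Delta_0$. At the start of such a round, every point of the set satisfies $\CR(z_i,\cdot)\ge c\,\delta_i$, again by Koebe's theorem. So the product accumulated up to then is at most $C$. Active points stay active, so $R'=1$ unless $\cA$ occurs in the last of these rounds. By Lemma~\ref{lem:moment},
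\[
\E[R']\le1+C\,\E\big[\#\{\text{rounds with }\Delta<\Delta_0\text{ in which }\cA\text{ occurs}\}\big].
\]
After a round in which $\cA$ occurs, either the points are split or $\Delta\ge\Delta_*$. So at most one of the rounds counted here has $\Delta<\Delta_*$, and $\E[R']\le C$.

\emph{Rounds with $\Delta\ge\Delta_0$.} If such a round does not split, then $e^{\mathrm i\omega}$ and $e^{\mathrm i(\pi-\omega)}$ lie in the same component of $\bbH\setminus\eta([0,\infty))$. Almost surely $\eta$ stays at a positive distance from $\pm1$ and separates these two points. Since $\omega\to0$ as $\Delta\to\infty$, the probability of not splitting tends to $0$ as $\Delta_0\to\infty$. We apply H\"older's inequality, and Lemma~\ref{lem:moment} with a slightly larger $\alpha$. For large $\Delta_0$ this gives, conditionally on the past,
\[
\E[R;\text{ no split}]\le\tfrac12,\qquad K^2\,\P[\text{no split}]\le\tfrac12.
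\]
Summing two geometric series bounds the contribution of these rounds.
\end{proof}

\section{CLE observables via sewing and proofs of the theorems}\label{sec:proof}

Fix $\alpha>0$ with $\max_ix_i\le\alpha<1-\kappa/8$. Hyperbolic distances increase when a domain shrinks. So Proposition~\ref{prop:factor}(i) gives, for every labeled domain $U\subset D$,
\begin{equation}\label{eq:bound}
|F_U|\le C\prod_{z_i\in U}\Big(\frac{\rho_i(D)}{\rho_i(U)}\Big)^{\alpha},
\end{equation}
where $C$ depends on the original configuration but not on $U$.

\subsection{The correlation function is a martingale}

\begin{lemma}\label{lem:step}
Perform one step in a labeled domain $U\subset D$, and let $U'$ run over the resulting cells. If $U$ is Dobrushin, then $F_U=\E[\prod_{U'}F_{U'}]$. If $U$ is plain with label $a$, then
\[
F_U=\E\Big[\sum_bP(a,b)\prod_{U'}F_{U'}\Big].
\]
\end{lemma}

\begin{proof}
By conformal covariance we may work in $\bbH$. In the plain case, let
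\[
X_t=\overline F_a\big(V_t,W_t;g_t(\mathbf z)\big)\prod_{z_i\in U}|g_t'(z_i)|^{x_i}=\sum_bP(a,b)F_{U_t},\qquad t<T.
\]
By Proposition~\ref{prop:average}, $X_0=F_U$, and It\^o's formula applies to $X$ even across the times when $V_t=W_t$. These times have Lebesgue measure zero. At all other times the drift vanishes, by~\eqref{eq:pde} and~\eqref{eq:sde}. So $X$ is a local martingale on $[0,T)$.

By~\eqref{eq:bound} and Lemma~\ref{lem:moment}, $\sup_{t<T}|X_t|$ is integrable. By Proposition~\ref{prop:factor}(ii) and the last paragraph of Section~\ref{subsec:step}, $X_t\to\sum_bP(a,b)\prod_{U'}F_{U'}$ as $t\uparrow T$. Dominated convergence gives the identity. The Dobrushin case is the same, with $F_{ab}(-\infty,W_t;\cdot)$ in place of $\overline F_a$.
\end{proof}

Each step in a plain cell introduces one new height, that of the loop being traced when the step ends. Given the exploration, the label of every cell is a boundary label of $D$ or one of these heights. By Proposition~\ref{prop:markov}, the parent of the new loop is the loop whose height labels the plain cell, if there is one. So the successive sums over $b$ in Lemma~\ref{lem:step} are exactly the sum $\langle\cdot\rangle$. With $K_0=2\max_a\sum_b|P(a,b)|$, every function $Y$ of these heights satisfies
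\begin{equation}\label{eq:variation}
|\langle Y\rangle|\le K_0^\cN\max|Y|.
\end{equation}
By Proposition~\ref{prop:separate} and H\"older's inequality, we can choose $\Delta_0$ so that
\begin{equation}\label{eq:dominant}
\Xi:=K_0^\cN\prod_{i=1}^n\Big(\frac{\rho_i(D)}{\rho_i(D_i)}\Big)^\alpha\quad\text{is integrable.}
\end{equation}
Let $a_i$ be the label of the final cell $D_i$.

\begin{proposition}\label{prop:stopped}
We have $F_D=\E\big\langle\prod_{i=1}^n\varphi_{m_i}(a_i)\CR(z_i,D_i)^{-x_i}\big\rangle$.
\end{proposition}

\begin{proof}
Let $S_k=\langle\prod_UF_U\rangle$, where $U$ runs over the cells present after $\min(k,\cN)$ steps. By~\eqref{eq:bound} and~\eqref{eq:variation}, $|S_k|\le C\Xi$. By Lemma~\ref{lem:step}, $(S_k)$ is a martingale. Hence $F_D=S_0=\E[S_\cN]$, and~\eqref{eq:onept} identifies $S_\cN$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Consider a nested $\CLE_\kappa$ in $\D$, and let $N(t)$ be the number of loops around $0$ with conformal radius larger than $e^{-t}$. Let $u_m(t)=\E[\lambda_m^{N(t)}]$, with $0^0=1$. In Appendix~\ref{app:onept} we deduce from~\cite{SSW} that
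\begin{equation}\label{eq:renewal}
e^{x_mt}u_m(t)\text{ is bounded on }[0,\infty)\text{ and tends to }k_m\text{ as }t\to\infty .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The expectation in the theorem converges absolutely, because $N(t)$ has all exponential moments. Condition on the exploration of Section~\ref{subsec:separate}, and write $\CR_i=\CR(z_i,D_i)$. The cells $D_i$ carry independent nested CLEs. Every other loop that surrounds a marked point has been met by the exploration, and its component containing that point has appeared as a cell.

If $\CR_i\le\eps_i$, then $H_{\eps_i}(z_i)$ does not involve the loops in $D_i$. In this case we put $Y_i=\Phi_{m_i}^{\eps_i}(z_i)$. If $\CR_i>\eps_i$, we sum $\Phi_{m_i}^{\eps_i}(z_i)$ over the heights inside $D_i$ using $P\varphi_m=\lambda_m\varphi_m$, and then average over the loops in $D_i$. This gives
\[
Y_i=k_{m_i}^{-1}\eps_i^{-x_i}\,\varphi_{m_i}(a_i)\,u_{m_i}\big(\log(\CR_i/\eps_i)\big).
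\]
By conditional independence,
\begin{equation}\label{eq:Y}
\E\Big\langle\prod_i\Phi_{m_i}^{\eps_i}(z_i)\Big\rangle=\E\Big\langle\prod_iY_i\Big\rangle .
\end{equation}
By~\eqref{eq:renewal}, $Y_i\to\varphi_{m_i}(a_i)\CR_i^{-x_i}$ as $\eps_i\to0$. In both cases, for $\eps_i\le1$ we have
\begin{equation}\label{eq:Ybound}
|Y_i|\le C\CR_i^{-x_i}\quad\text{if }x_i>0,\qquad\qquad |Y_i|\le C\big(1+\CR(z_i,D)^{-x_i}\big)\quad\text{if }x_i<0.
\end{equation}
Hence $|\langle\prod_iY_i\rangle|\le C\Xi$. The limit now follows from~\eqref{eq:dominant}, dominated convergence and Proposition~\ref{prop:stopped}. The remaining assertions follow from Proposition~\ref{prop:blocks}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:potts}]
For $(p,q)=(5,6)$ we have $\kappa=24/5$, $\mathsf c=4/5$ and $x_3=2/15$. Also
\[
(d_1,\dots,d_5)=(1,\sqrt3,2,\sqrt3,1),\qquad (\varphi_3(1),\dots,\varphi_3(5))=(1,0,-\tfrac12,0,1).
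\]
Loops of odd generation have height $2$ or $4$, where $\varphi_3$ vanishes. From either of these heights, $P$ moves to $3$ with probability $2/3$ and to $\{1,5\}$ with probability $1/3$. So the values of $\varphi_3$ on the loops of even generation are independent, and $\varphi_3(H_\eps(\cdot))$ has the law of $\sigma_\eps(\cdot)$. Theorem~\ref{thm:main} gives the limit. Finally $M_3=L_{3,2}$, whose Verma module has a singular vector at level six.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:field}}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
In the unitary case $x_m\in(0,\frac12)$ for all $m\in\cM$, and $\langle\cdot\rangle$ is an average. By~\eqref{eq:Y}, \eqref{eq:Ybound} and the uniform bound in Proposition~\ref{prop:separate},
\begin{equation}\label{eq:uniform}
\Big|\E\Big[\prod_{i=1}^n\Phi_{m_i}^{\eps_i}(z_i)\Big]\Big|\le C(\kappa,n)\prod_{i=1}^n\min\big(\CR(z_i,D),\delta_i\big)^{-x_i}.
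\end{equation}
The right side is locally integrable on $D^n$. To see this, split the integral according to the nearest neighbor of each point. The resulting edges form a forest, and each edge carries an exponent smaller than $1$. We may therefore integrate out the leaves one at a time. By Theorem~\ref{thm:main} and dominated convergence, all joint moments of the variables $(\Phi_{m_i}^{\eps_i},f_i)$ converge to the integrals in (i).

For $\phi\in C_c^\infty(D)$, the squared $H^{-2}(\C)$ norm of $\phi\cdot(\Phi_m^\eps-\Phi_m^{\eps'})$ is a double integral against a bounded kernel. Its expectation tends to $0$ as $\eps,\eps'\to0$, by~\eqref{eq:uniform} and Theorem~\ref{thm:main} with $n=2$. So $\Phi^\eps_m$ converges. Since moments of every order are bounded, they converge to the moments of the limit. This proves (i).

For (ii), observe that $|f'(z)|^{x_m}\widetilde\Phi_m^\eps(f(z))=\Phi_m^{\eps/|f'(z)|}(z)$. The second moment computation above allows the cutoff to depend on $z$, and shows that this field also converges to $\Phi_m$.

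For (iii), the double of $L\D$ is obtained by sewing a sphere carrying the $z_i$ to a sphere carrying the $\bar z_i$, with parameter $L^{-2}$. All the bulk ribbons pass through the neck, and the boundary ribbon encircles it. Decompose the identity of $\bigotimes_iM_{m_i}$ as $\sum_j\iota_j\circ\pi_j$, where each term factors through a simple object. In each term the boundary ribbon acts as a scalar, which is $d_a$ if the simple object is the unit. In the unitary case all other simple objects have positive weight. By Proposition~\ref{prop:sew}, only the terms passing through the unit survive as $L\to\infty$. Up to the normalization of the fields, their sum is
\[
\sum_jZ(\pi_j)(z_1,\dots,z_n)\,Z(\iota_j)(\bar z_1,\dots,\bar z_n),
\]
where $(\pi_j)$ and $(\iota_j)$ are dual bases of the morphisms to and from the unit. This pairing of holomorphic and antiholomorphic blocks is the sphere correlation function of the diagonal model~\cite{FFFS}.
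\end{proof}

\appendix

\section{Background on Loewner evolutions}\label{app:loewner}

We verify the formulas used in Lemma~\ref{lem:moment}. Write $g_t(z)-W_t=\zeta=X+\mathrm iY$ and $\theta=\arg\zeta=v+\vartheta$. In half plane coordinates the conformal radius is $2Y/|g_t'(z)|$, and the Green function is $\log|(\zeta_i-\bar\zeta_j)/(\zeta_i-\zeta_j)|$. Loewner's equation gives
\[
\dot\tau=\frac{4Y^2}{|\zeta|^4},\qquad \frac d{dt}\mathsf G_{ij}=-\frac{4Y_iY_j}{|\zeta_i|^2|\zeta_j|^2}=-\sqrt{\dot\tau_i\dot\tau_j}.
\]
In the plain case, $\frac d{dt}\log(g_t(z)-V_t)=\frac2{\zeta(W-V)}$ and $W-V=Y\frac{\sin\vartheta}{\sin v\sin\theta}$. Hence
\[
\dot v=-\frac{2Y}{|\zeta|^2(W-V)}=-\frac{\sin v}{2\sin\vartheta\sin\theta}\,\dot\tau=-\frac12(\cot\vartheta-\cot\theta)\,\dot\tau .
\]
By It\^o's formula and~\eqref{eq:sde},
\[
d\theta=\Big(\frac\kappa4-1\Big)\cot\theta\;\dot\tau\,dt+\frac Y{|\zeta|^2}\,dW_t
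=\Big(\frac\kappa4-1\Big)\cot\theta\;\dot\tau\,dt-\frac{\kappa-6}2\,\dot v\,dt+\frac{\sqrt{\kappa\dot\tau}}2\,dB_t .
\]
Subtracting $\dot v\,dt$ gives~\eqref{eq:angles}. In the Dobrushin case the terms with $\dot v$ are absent and $\vartheta=\theta$.

\section{The one-point function}\label{app:onept}

We prove~\eqref{eq:renewal}. Put $e_0=(q-p)/q=1-4/\kappa$, $e_m=m/q$ and $\Theta(y)=(e_0^2+8y/\kappa)^{1/2}$, so that $\Theta(x_m)=e_m$. By~\cite{SSW}, the successive decrements of the log conformal radius of the loops around $0$ are independent copies of a positive variable $J$ with
\[
\phi(y):=\E[e^{yJ}]=\frac{\cos\pi e_0}{\cos\pi\Theta(y)},\qquad \Re y\le0 .
\]
We have $\lambda_m=\cos\pi e_m/\cos\pi e_0$. If $\Re y$ is sufficiently negative, summing over the value of $N(t)$ gives
\[
\int_0^\infty e^{yt}\big(u_m(t)-1\big)\,dt=\frac{\phi(y)-1}{y\,(1-\lambda_m\phi(y))}+\frac1y
=\frac{\cos\pi e_0-\cos\pi e_m}{y\,\big(\cos\pi\Theta(y)-\cos\pi e_m\big)} .
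\]
The right side is meromorphic in $y$. It decays like $\exp(-c|\Im y|^{1/2})$, uniformly in vertical strips. Its only poles to the left of $y_1=\frac\kappa8((2-e_m)^2-e_0^2)$ are the simple poles at $0$ and $x_m$. Their residues are $1$ and
\[
-\frac{\kappa e_m(\cos\pi e_0-\cos\pi e_m)}{4\pi x_m\sin\pi e_m}=-k_m .
\]
We invert the Laplace transform and move the contour to $\Re y=y_2$, where $\max(0,x_m)<y_2<y_1$. This yields $u_m(t)=k_me^{-x_mt}+O(e^{-y_2t})$ for $t\ge0$, which proves~\eqref{eq:renewal}.

\end{document}
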